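\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\clip}{clip}

\title{Approximating Max-Cut within $0.8$ with Sublinearly Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Max-Cut value of every graph with $m$ edges can be approximated within
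ratio $0.8$ using $O(m^{1-\delta})$ queries, for an absolute constant $\delta>0$.
No density or expansion is assumed. The algorithm also builds an oracle for a cut that
attains this ratio in expectation.

The result follows from a sublinear-query algorithm for the Goemans--Williamson
relaxation. If the relaxation has normalized value $\sigma$, the algorithm approximates
the odds $\sigma/(1-\sigma)$ within a factor of $\sqrt2$, up to an arbitrarily small
additive error in $\sigma$. This factor is within $5\%$ of optimal: achieving $1.35$
requires $\Omega(m)$ queries, even on graphs of bounded degree.
\end{abstract}

\section{Introduction}

In Max-Cut, one splits the vertices of a graph into two sides so that as many edges as
possible cross. Let $G$ have $m$ edges and no self-loops; parallel edges are allowed.
Write $\OPT$ for the largest \emph{fraction} of edges in a cut. The semidefinite
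relaxation of the problem is
\[
 \SDP:=\max_{\|x_v\|=1}\ \frac1m\sum_{uv\in E(G)}\frac{1-\langle x_u,x_v\rangle}{2}.
\]
A random cut contains half the edges in expectation, so ratio $1/2$ can be achieved
without looking at $G$. Goemans and Williamson~\cite{gw} proved that
$0.878\cdot\SDP\le\OPT\le\SDP$, and their ratio is optimal for polynomial time under the
Unique Games Conjecture~\cite{kkmo}. We ask how much of this improvement is available to
an algorithm that reads a vanishing fraction of the graph.

A \emph{half-edge} is a pair $(v,i)$ with $1\le i\le\deg(v)$. A \emph{query} returns the
degree of a given vertex, the other half of a given half-edge, or a uniformly random
half-edge. The algorithm knows $m$ up to a constant factor. Sorted adjacency arrays
support each query with $O(\log m)$ probes. For graphs with $n$ vertices, bounded degree
and $\Omega(n)$ edges, this is the usual adjacency-list model, up to constant factors.
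Throughout, ``with high probability'' means with probability $1-o(1)$.

\subsection{Sublinear algorithms for sparse graphs}

Vertex sampling solves the problem when degrees are large. Bender and
Krauthgamer~\cite{bk} showed that in a simple graph of average degree $\bar d$, the
subgraph induced by $O(\eps^{-2}n/\bar d)$ random vertices determines the Max-Cut value
within a factor $1\pm\eps$. When $\bar d$ is constant, this sample has linear size.

Sparse graphs are provably harder. Any fixed ratio above $1/2$ requires $\Omega(\sqrt n)$
queries~\cite{y11}, and any fixed ratio above $16/17$ requires $\Omega(n)$
queries~\cite{bot}. The known algorithms concern graphs that are bipartite or nearly so.
Goldreich and Ron~\cite{gr} distinguish $\OPT=1$ from $\OPT\le1-\xi$. Fei and
Rubinfeld~\cite{fr} asked whether, for some constant $\xi>0$, sublinearly many queries
can distinguish $\OPT\ge1-\xi$ from $\OPT\le\frac12+\xi$. A ratio of $0.8$ asks for much
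more, since it must already detect cuts that contain $63\%$ of the edges.

\subsection{Results}

\begin{theorem}[Approximating Max-Cut, proved in Section~\ref{sec:recovery}]\label{thm:cut}
There are a constant $\delta>0$ and an algorithm that makes $O(m^{1-\delta})$ queries to
any graph and, with high probability, outputs a number in $[0.8\OPT,\ \OPT]$.

Moreover, for every $\gamma>0$ there is $\delta>0$ such that $O(m^{1-\delta})$ queries
suffice to define a random cut of expected value at least $0.8\OPT$, in which the side
of any vertex can be found with $O(m^\gamma)$ further queries.
\end{theorem}

The theorem is obtained by rounding an approximate solution of the relaxation.

\begin{theorem}[Approximating the relaxation, follows from Theorem~\ref{thm:main}]\label{thm:sdp}
For every $\eps>0$ there are $\delta>0$ and an algorithm that makes $O(m^{1-\delta})$
queries to any graph and, with high probability, outputs $\sigma\ge1/2$ with
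\[
 \sigma\ \le\ \SDP\ \le\ \frac{\sqrt2\,\sigma}{\sqrt2\,\sigma+(1-\sigma)}+\eps .
\]
\end{theorem}

The fraction on the right is the number whose odds are $\sqrt2$ times those of $\sigma$.
Little room remains to improve this factor.

\begin{theorem}[Lower bound, follows from Theorem~\ref{thm:lower}]\label{thm:lowerintro}
If $\sqrt2$ is replaced by $1.35$ and $\eps$ is a sufficiently small constant, the task in
Theorem~\ref{thm:sdp} requires $\Omega(m)$ queries, even at maximum degree $81$.
\end{theorem}

\paragraph{Consequences.}
Sublinearly many queries approximate $\SDP$ within ratio $0.853$. They distinguish
$\OPT\ge1-\xi$ from $\OPT\le1-1.2\sqrt\xi$ for every fixed $\xi>0$. They also distinguish
$\OPT\ge0.586$ from $\OPT\le\frac12+\xi$ for some $\xi>0$, which is a strong form of the
statement asked about in~\cite{fr}. See Corollary~\ref{cor:gaps}.

\paragraph{Limitations.}
The upper bounds count queries. One step searches exhaustively over data already read,
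so we make no claim of sublinear running time. The exponent $\delta$ is very small, and
the best ratio for Max-Cut remains undetermined.

\subsection{Techniques}

The sampling error in~\cite{bk} is governed by the Euclidean norms of the rows of the
weight matrix. We apply this principle to a power of the matrix. Suppose $N$ has $D$
nonzero entries per row, and that its eigenvalues lie in $[-1,1]$ apart from a few
outliers of size $\mu$. The rows of $N^{2r}$ should then have constant norm, so a sample of
about $n\mu^{-4r}$ vertices should reveal the outliers. An entry of $N^{2r}$ is the inner
product of two rows of $N^r$, each of which costs $D^r$ queries. The total is
$n(D/\mu^4)^r$, which is sublinear when $\mu>D^{1/4}$.

Two obstacles stand between this calculation and a worst-case algorithm. First, we must
produce such a matrix $N$ from the graph. We use a rational function of Zolotarev type,
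and the condition $\mu>D^{1/4}$ becomes the factor $\sqrt2$. Second, small vertex sets of
many different sizes may carry large eigenvalues, and these dominate high powers of $N$.
We delete such sets while the power is being computed. Because the deleted set only
grows, a log-convexity argument shows that the eigenvalues of interest survive.

\subsection{Related work}

\paragraph{Testing nearly bipartite graphs.}
Collisions between random walks underlie the tester of~\cite{gr}, which Fei and
Rubinfeld~\cite{fr} analyzed through the relaxation. Peng and Yoshida~\cite{py} and Jha
and Kumar~\cite{jk} treat nearly bipartite graphs that are expanders or are clusterable.
Yoshida~\cite{y26} studies tolerant testing without these assumptions. Distinguishing
$\OPT\ge1-\xi$ from $\OPT\le\frac12+\xi$ requires $n^{1/2+\Omega_\xi(1)}$
queries~\cite{ckkmp}.

\paragraph{Sources of the tools.}
The dichotomy between local structure and a low-dimensional subspace that can be searched
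is in the spirit of Arora, Barak, and Steurer~\cite{abs}. The outer loop is a
primal--dual scheme~\cite{ak} run with online gradient descent~\cite{zink}. The
sparsification argument follows Bilu and Linial~\cite{bl}, and the particle system
iterates a rejection-sampling step of Tang~\cite{tang}. The column-sampling argument is
standard for Nystr\"om approximation~\cite{bach}. We also use the zig-zag
product~\cite{rvw} and outward rotations~\cite{zwick}. The lower bound uses the planted
2-in-4 model~\cite{zk}, Fisher's path inequality~\cite{fisher}, and a potential function
in the style of Burkholder's martingale inequalities.

\section{Query Complexity for the Semidefinite Relaxation}\label{sec:main}

We first prove a statement about sparse matrices and transfer it to graphs in
Section~\ref{sec:recovery}. Let $V$ be an index set of size $n$, whose elements we call
vertices. We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|M\|_\infty$
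for the largest absolute row sum of a matrix. For symmetric $M$, the latter bounds the
operator norm on every $\ell_p$. A vector $Y\in\R^V$ is identified with a diagonal
matrix, and $\bar Y$ is the mean of its entries. The map $\clip$ truncates each coordinate
to $[-1,1]$, and $t_+=\max\{t,0\}$.

Fix an integer $d$ and a small $\eps>0$. The input is a symmetric $A\in\R^{V\times V}$
with at most $d$ nonzero entries per row and $\|A\|_\infty\le1-\eps$. A query returns a
row or a uniformly random vertex. A \emph{solution} consists of vectors $x_v$ of norm at
most $1$. Its value is $\frac1n\sum_{u,v}A_{uv}\langle x_u,x_v\rangle$, and $\sdp(A)$ is
the largest value. An \emph{oracle of cost $q$} computes any requested coordinate with at
most $q$ queries. All random choices are fixed in advance, so repeated calls agree. Set
\[
 \lambda_0:=3-2\sqrt2,\qquad f(s):=\frac{s+\lambda_0}{1+\lambda_0s},
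 \qquad\text{so that}\qquad
 \frac{1+f(s)}{1-f(s)}=\sqrt2\,\frac{1+s}{1-s}.
\]
On $[0,1]$, the function $f$ is increasing, concave and $1$-Lipschitz.

\begin{theorem}[Solving the relaxation]\label{thm:main}
For every $d,\eps$ and $\gamma>0$ there are $\delta>0$ and an algorithm with the following
property. Given $s\in[0,1]$, it makes $O(n^{1-\delta})$ queries. With high probability it
either correctly reports that $\sdp(A)\le f(s)+3\eps$, or returns an oracle of cost
$O(n^\gamma)$ for a solution of value at least $s$.
\end{theorem}

\subsection{Proof overview}

The dual program asks for $Y\ge0$ of small mean with $A\preceq Y$.
Section~\ref{sec:outer} reduces the theorem to the following task: if $\sdp(A)$ exceeds
$f(\bar Y)$, find a bounded vector that violates $A\preceq Y$ by $\Omega(n)$.

Section~\ref{sec:T} defines a matrix $T$ whose eigenvalues below $1$ correspond to
violations. The hypothesis on $\sdp(A)$ gives eigenvalues below $1/\sqrt2$.
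Section~\ref{sec:filter} converts $T$ into a matrix $N$ with $D$ entries per row, sending
eigenvalues above $1$ close to zero and those below $1/\sqrt2$ beyond $D^{1/4}$.

Section~\ref{sec:delete} takes powers of $N$ while deleting vertices. If the Frobenius
norms of these powers are large, applying them to random signs gives a violation.
Otherwise, Section~\ref{sec:sample} finds a violation in the span of a few sampled
columns.

\subsection{Reduce the problem to finding a violation}\label{sec:outer}

\begin{lemma}[Separation]\label{lem:sep}
There are $\eta,c_1\in(0,1)$, depending only on $d$ and $\eps$, such that the following
holds for every fixed $0<\gamma\le1/2$. Given access to $A$ and to $Y\in[0,1-\eps]^V$, an
algorithm makes $O(n^{1-c_1\gamma})$ queries to them. With high probability it either
correctly reports that $\sdp(A)\le f(\bar Y)+2\eps$, or returns an oracle of cost
$O(n^\gamma)$ for some $z\in[-1,1]^V$ with $z^\top(A-Y)z\ge\eta n$.
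\end{lemma}

Since $\eta$ does not depend on $\gamma$, we can nest a constant number of calls at
rapidly increasing scales.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:sep}]
We may assume $\eta\le\eps/3$ and $\gamma\le1/2$. Let $R=\lceil4/\eta^2\rceil$,
$\gamma_R=\gamma/2$ and $\gamma_j=c_1\gamma_{j+1}/4$. Start from $Y_1=0$. In round
$j\le R$, estimate $\bar Y_j$ within $\eta$ from $O(\log n)$ samples.
\begin{itemize}
\item If the estimate is at least $s+2\eta$, set $\Delta_j=-\one$.
\item Otherwise apply Lemma~\ref{lem:sep} to $Y_j$ with parameter $\gamma_j$. If it
reports an upper bound, then $\sdp(A)\le f(s)+3\eps$ and we stop. If it returns $z_j$,
set $\Delta_j(v)=z_j(v)^2$.
\end{itemize}
Let $Y_{j+1}$ be the projection of $Y_j+\frac\eta2\Delta_j$ onto $[0,1-\eps]^V$.

A coordinate of $Y_j$ costs $O(n^{\gamma_1+\dots+\gamma_{j-1}})=O(n^{c_1\gamma_j/2})$
queries to $A$. Thus round $j$ costs $O(n^{1-c_1\gamma_j/2})$, and a coordinate of any
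$z_j$ costs $O(n^\gamma)$. We take $\delta=c_1\gamma_1/2$.

Suppose all rounds are completed. For every $Y\in[0,1-\eps]^V$,
\[
 \|Y_{j+1}-Y\|^2\le\|Y_j-Y\|^2-\eta\langle Y-Y_j,\Delta_j\rangle+\eta^2n/4,
\]
and summing gives $\sum_j\langle Y-Y_j,\Delta_j\rangle\le\eta Rn/2$. Let $b$ count the
rounds of the first kind, and let $Z=\sum z_jz_j^\top$ over the others. By construction,
$\sum_j\langle Y_j,\Delta_j\rangle\le\langle A,Z\rangle-bsn-\eta Rn$. Adding the two bounds
and maximizing over $Y$ yields
\begin{equation}\label{eq:regret}
 \langle A,Z\rangle>bsn+(1-\eps)\sum_v(Z_{vv}-b)_+ .
\end{equation}
Since $\|A\|\le1-\eps$, this forces $b>0$.

Put $x'_v=(z_j(v))_j/\sqrt b$, $\rho_v=\max\{1,\|x'_v\|\}$ and $x_v=x'_v/\rho_v$. Then
\[
 |\langle x'_u,x'_v\rangle-\langle x_u,x_v\rangle|\le\rho_u\rho_v-1
 \le\tfrac12(\rho_u^2-1)+\tfrac12(\rho_v^2-1).
\]
As $\rho_v^2-1=(Z_{vv}-b)_+/b$ and $\|A\|_\infty\le1-\eps$, inequality~\eqref{eq:regret}
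shows that $x$ has value at least $s$.
\end{proof}

The rest of this section proves Lemma~\ref{lem:sep}. Implicit constants, including the
exponents in $\poly(\cdot)$, may depend on $d$ and $\eps$.

\subsection{Express both comparisons through one matrix}\label{sec:T}

Define the diagonal matrices
\[
 \kappa:=\frac{1-Y}{1+Y},\qquad Y_\zeta:=\frac{1-\zeta\kappa}{1+\zeta\kappa},\qquad
 \Theta:=(1-Y^2)^{-1/2},
\]
and the symmetric matrix
\[
 T:=\kappa^{-1/2}(1-A)(1+A)^{-1}\kappa^{-1/2}.
\]
The entries of $\kappa$ lie in $[\eps/2,1]$, so the spectrum of $T$ lies in
$[\eps/2,4/\eps^2]$. We have $Y_\zeta=Y$ at $\zeta=1$, and $Y_\zeta=f(Y)$ at
$\zeta=1/\sqrt2$. Fix $\zeta_0:=1/\sqrt2-\eps/2$. Since $|\partial_\zeta Y_\zeta|\le2$ for
$\zeta\ge0$, we have $0\le Y_{\zeta_0}\le f(Y)+\eps$. Direct substitution gives
\begin{equation}\label{eq:T}
 \zeta-T=2\kappa^{-1/2}\bigl[(1+Y_\zeta)^{-1}-(1+A)^{-1}\bigr]\kappa^{-1/2}.
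\end{equation}

\begin{lemma}[Comparison of quadratic forms]\label{lem:forms}
\emph{(a)} If $x=\Theta u$, then $2x^\top(A-Y)x\ge u^\top(1-T)u$.

\noindent\emph{(b)} If $y=\kappa^{1/2}(1+A)x$, then
$y^\top(\zeta_0-T)y\ge2x^\top(A-Y_{\zeta_0})x$.
\end{lemma}

\begin{proof}
For positive definite $C$, we have $w^\top C^{-1}w\ge2w^\top x-x^\top Cx$. For (a), use
this in~\eqref{eq:T} with $C=1+A$ and $w=\kappa^{-1/2}u=(1+Y)x$. For (b), use it with
$C=1+Y_{\zeta_0}$ and $w=\kappa^{-1/2}y=(1+A)x$.
\end{proof}

\begin{lemma}[From spectral mass to a bounded violation]\label{lem:clip}
For $\theta\in(0,1]$ and $L\ge1$ there are $b,\eta'>0$, depending only on
$\theta,L,\eps$, and a matrix $H$ whose rows cost $O_{\theta,L}(1)$ queries, with the
following property. If a random vector $y$ satisfies
\[
 \E\|y\|_4^4\le Ln,\qquad \E\|(\theta-T)_+y\|^2\ge n/L,
\]
then $\E\,z^\top(A-Y)z\ge\eta'n$ both for $z=\clip(b\Theta(\theta-T)_+y)$ and for
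$z=\clip(bHy)$.
\end{lemma}

\begin{proof}
Let $u=(\theta-T)_+y$ and $x=\Theta u$. Since $\E\|y\|^2\le\sqrt Ln$, H\"older's
inequality gives
\[
 \E\,u^\top(1-T)u\ge\E\,y^\top(\theta-T)_+^3y
 \ge\frac{(\E\|u\|^2)^{3/2}}{(\E\|y\|^2)^{1/2}}\ge\frac n{L^2}.
\]
By Lemma~\ref{lem:forms}(a), $\E\,x^\top(A-Y)x\ge n/(2L^2)$.

Fix $\omega>0$. Approximate $(\theta-t)_+$ on $[0,4/\eps^2]$ by a polynomial, and then
replace $(1+A)^{-1}$ in $T$ by a long partial sum of its power series. This gives a matrix
$H$ with $\|H-\Theta(\theta-T)_+\|\le\omega$. Its rows cost $O_\omega(1)$ queries, and its
absolute row and column sums are $O_\omega(1)$. Truncating the coordinates of $Hy$ at
$\pm1/b$ changes it by at most $b^2\E\|Hy\|_4^4=O_\omega(b^2Ln)$ in expected squared norm.

Truncation is $1$-Lipschitz. So for small $b$, the truncations of both $x$ and $Hy$ are
within $O(\omega^2Ln)$ of $x$ in expected squared norm. We have $\|A-Y\|\le2$ and
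$\E\|x\|^2=O(Ln)$. Hence, for small $\omega$, both truncations have expected quadratic form
at least $n/(4L^2)$. Take $\eta'=b^2/(4L^2)$.
\end{proof}

\begin{corollary}[A violation at the bottom of the spectrum]\label{cor:witness}
There is $\eta_0>0$, depending only on $\eps$, such that the following holds if
$\sdp(A)>f(\bar Y)+2\eps$. Some vector $u$ with $\|u\|=O(\sqrt n)$, spanned by eigenvectors
of $T$ with eigenvalues at most $\zeta_0$, satisfies $z^\top(A-Y)z\ge\eta_0n$ for
$z=\clip(\Theta u)$.
\end{corollary}

\begin{proof}
Write the Gram matrix of an optimal solution as $\sum_ia_ia_i^\top$ with orthogonal $a_i$.
Let $x=\sum_i\pm a_i$ with independent uniform signs. Then $\|x\|^2\le n$ and
$\E x_v^4\le3$. Concavity of $f$ gives $\E\,x^\top(A-Y_{\zeta_0})x\ge\eps n$.

The vector $y=\kappa^{1/2}(1+A)x$ has $\|y\|\le2\sqrt n$ and $\E\|y\|_4^4\le48n$. By
Lemma~\ref{lem:forms}(b) and Cauchy--Schwarz, $\E\|(\zeta_0-T)_+y\|^2\ge\eps^2n$. Apply
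Lemma~\ref{lem:clip} with $\theta=\zeta_0$, and take the best outcome of
$u=b(\zeta_0-T)_+y$.
\end{proof}

\subsection{Amplify the gap with a sparse matrix}\label{sec:filter}

\begin{lemma}[Sparse filter]\label{lem:filter}
There is $c\in(0,1/8)$, depending only on $\eps$, such that the following hold for
arbitrarily large $D$.
\begin{enumerate}
\item[(a)] There is a Lipschitz function $\Psi\ge0$ on $[0,4/\eps^2]$, depending only on
$\eps$ and $D$, with
\[
 \Psi\ge D^{1/4+c}\text{ on }[0,\zeta_0],\qquad
 \Psi\le\tfrac1{10}\text{ on }[1,4/\eps^2],\qquad \|\Psi(T)\|_\infty\le\sqrt D.
\]
\item[(b)] There is a random symmetric matrix $N$ with $\|N\|_\infty\le\sqrt D$. Each of
its rows has at most $D$ nonzero entries and costs $\poly(D)$ queries.
\item[(c)] With probability at least $1/2$, there is a set $B_0$ of at most
$n\exp(-D^{c/5})$ vertices such that the principal submatrix of $N-\Psi(T)$ on
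$V\setminus B_0$ has norm at most $1/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choose the function.} Lemma~\ref{lem:rational} provides a rational function $P$,
with $|P|\le1$ on the closed right half-plane, and numbers $\beta\in(0,1)$ and
$c\in(0,1/8)$. They satisfy $|P|\le\beta$ on $[1,4/\eps^2]$ and $P\ge\beta^{1/2-4c}$ on
$[0,\zeta_0]$. This is the only use of $\zeta_0<1/\sqrt2$. For a large integer $q$, put
\[
 D=\beta^{-4q},\qquad \Psi=D^{1/2-c}P^{2q}.
\]
Then $\Psi\ge D^{1/4+c}$ on $[0,\zeta_0]$ and $\Psi\le D^{-c}$ on $[1,4/\eps^2]$.

\emph{Bound the row sums.} Let $\mathcal C$ be the boundary of the right half-disc of
radius $8/\eps^2$ centered at $0$. Then
$\Psi(T)=\frac1{2\pi i}\oint_{\mathcal C}\Psi(\zeta)(\zeta-T)^{-1}d\zeta$, and
by~\eqref{eq:T},
\[
 (\zeta-T)^{-1}=\tfrac12\kappa^{1/2}(1+A)(A-Y_\zeta)^{-1}(1+Y_\zeta)\kappa^{1/2}.
\]
On the imaginary axis, the entries of $Y_\zeta$ have modulus $1$. On the arc, they are
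within $\eps/2$ of $-1$. Hence the series
$(Y_\zeta-A)^{-1}=\sum_j(Y_\zeta^{-1}A)^jY_\zeta^{-1}$ converges with ratio at most
$1-\eps/2$, in both absolute row sums and absolute column sums. It follows that
$\|\Psi(T)\|_\infty=O(D^{1/2-c})$, which proves (a).

Keep $O(\log D)$ terms of the series, integrate, take the real part and symmetrize. The
resulting matrix $M$ has $\|M-\Psi(T)\|\le D^{-c}$ and $\|M\|_\infty\le C_0D^{1/2-c}$ for a
constant $C_0$. Each row has $\poly(D)$ nonzero entries and costs $\poly(D)$ queries.

\emph{Sparsify.} Round each entry of $M$ to an adjacent multiple of $D^{-1/2}$, preserving
its expectation, independently up to symmetry. Call the result $M+E$. A vertex is
\emph{heavy} if its absolute row sum in $M+E$ exceeds $2C_0D^{1/2-c}$. By Bernstein's
inequality, this has probability $\exp(-\Omega(D^{1-c}))$. Obtain $N$ by setting the rows
and columns of heavy vertices to zero. This gives (b).

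For (c), let $t_*=D^{(1-c)/2}$ and write $|a|$ for the support size of $a$. Call a pair
$a,b\in\{0,\pm1\}^V$ \emph{bad} if, for some power of two $t\in[1,t_*]$,
\[
 a^\top Eb>x:=D^{-c/4}\bigl(t|a|+|b|/t\bigr).
\]
The left side has variance $O(D^{-c}|a|)$, and its independent terms are at most
$2D^{-1/2}$ in absolute value. Moreover,
\[
 x^2\ge D^{-c/2}|a|(|a|+|b|),\qquad x\sqrt D\ge D^{c/4}(|a|+|b|).
\]
So a given pair is bad with probability $\exp(-\Omega(D^{c/4})(|a|+|b|))$.

Let $B_0$ consist of the heavy vertices and the supports of all bad pairs whose joint
support is connected in the graph of $M$. At most $\poly(D)^\ell$ pairs have a connected
joint support of size $\ell$ containing a given vertex. Thus
$\E|B_0|\le n\exp(-\Omega(D^{c/4}))$, and Markov's inequality gives the size bound. Both
sides of the defining inequality are additive over connected components, so no pair
supported outside $B_0$ is bad.

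Let $y$ be a unit vector that vanishes on $B_0$. Let $y^i$ be its restriction to
$I_i=\{v:2^{-i-1}<|y_v|\le2^{-i}\}$. If $1\le2^{j-i}\le t_*$, then convexity and the choice
$t=2^{j-i}$ give
\[
 |(y^i)^\top Ey^j|\le D^{-c/4}\bigl(4^{-i}|I_i|+4^{-j}|I_j|\bigr)
 \le4D^{-c/4}\bigl(\|y^i\|^2+\|y^j\|^2\bigr).
\]
These terms contribute $O(D^{-c/4}\log D)$ to $|y^\top Ey|$. In each remaining term
$E_{uv}y_uy_v$, the smaller coordinate is at most $2/t_*$ times the larger. As no vertex
involved is heavy, these terms contribute $O(D^{1/2-c}/t_*)=O(D^{-c/2})$. This proves (c)
for large $D$.
\end{proof}

In the next two subsections, $D$ is a sufficiently large constant and $N$ is a fixed
outcome for which $B_0$ exists. The algorithm does not need to know $B_0$.

\subsection{Delete the vertices where growth occurs}\label{sec:delete}

We construct random sets $V=V_0\supseteq V_1\supseteq\dots\supseteq V_r$. Let $\Pi_\tau$ be
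the coordinate projection onto $V_\tau$, and define
\[
 F_0=I,\qquad F_{\tau+1}=\Pi_{\tau+1}NF_\tau,\qquad K_\tau=F_\tau F_\tau^\top,\qquad
 X=\sum_{\tau=0}^rK_\tau^2 .
\]
We would like to delete $v$ when its next row of $K$ is large. Computing that row costs
about $D^{2\tau}$ queries, which is too much. The following test costs about $D^\tau$.

Given $V_0,\dots,V_\tau$, run it independently for each $v\in V_\tau$. Put
\[
 h_0=F_\tau^\top Ne_v,\qquad h_j=F_jh_0\quad(j\le\tau),
 \qquad\text{so that}\quad h_{j+1}=\Pi_{j+1}Nh_j .
\]
At level $0$, place at each vertex $w$ an independent Poisson number of particles with
mean $D^{\tau-2}h_0(w)^2$. A particle at $w$ on level $j<\tau$ proposes each vertex $w'$
with probability $|N_{ww'}|/\sqrt D$. It then moves to $w'$ on level $j+1$ with probability
\[
 \frac{h_{j+1}(w')^2}{\sqrt D\sum_u|N_{w'u}|\,h_j(u)^2},
\]
which is at most $1$ by Cauchy--Schwarz. In all other cases it dies.
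\emph{Delete $v$ if, for some $j\le\tau$, at least $(2D)^{\tau-j}$ particles reach
level $j$.} The vertices not deleted form $V_{\tau+1}$.

By induction, the numbers of particles on level $j$ are independent Poisson variables with
means $D^{\tau-j-2}h_j(w)^2$. Markov's inequality and the case $j=\tau$ give
\begin{equation}\label{eq:test}
 \Prb(v\text{ is deleted})\le D^{-2}\sum_{j\le\tau}2^{j-\tau}\|h_j\|^2,\qquad
 \Prb(v\text{ is kept})\le e^{-\|h_\tau\|^2/D^2}.
\end{equation}

\begin{lemma}[Properties of the deletion process]\label{lem:process}\leavevmode
\begin{enumerate}
\item[(a)] Deciding whether $v\in V_\tau$ and computing row $v$ of $F_\tau$ requires at
most $(8D)^\tau$ rows of $N$.
\item[(b)] $\tr X\le n+\langle N^4,X\rangle$.
\item[(c)] $\E|V\setminus V_r|\le2\,\E\tr X/D$, and $\E X_{vv}^2=O(D^6)$ for every $v$.
\item[(d)] If $y$ is a unit vector supported on $V_r$, then
$y^\top K_ry\ge(y^\top Ny)^{2r}$.
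\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use induction on $\tau$. Checking that $v\in V_\tau$ and computing $h_0$ takes at most
$1+(D+1)(8D)^\tau\le\frac13(8D)^{\tau+1}$ rows. Run the test level by level, stopping when
$v$ is deleted. Advancing a particle from level $j$ uses two rows of $N$, one row of
$F_{j+1}$ and at most $D$ rows of $F_j$. Its cost is therefore at most $2(8D)^{j+1}$. All
particles together cost at most
\[
 \sum_{j<\tau}(2D)^{\tau-j}\cdot2(8D)^{j+1}\le\tfrac23(8D)^{\tau+1}.
\]

(b) We have
$\tr K_{\tau+1}^2\le\|NK_\tau N\|_F^2=\tr\bigl((N^2K_\tau)^2\bigr)\le\|N^2K_\tau\|_F^2
=\langle N^4,K_\tau^2\rangle$. Sum over $\tau$ and use $K_0=I$.

(c) At step $\tau$, the sum of $\|h_j\|^2$ over all tested vertices is at most
\[
 \|F_jF_\tau^\top N\|_F^2\le D\tr(F_j^\top F_jF_\tau^\top F_\tau)
 \le\tfrac D2\bigl(\tr K_j^2+\tr K_\tau^2\bigr).
\]
Summing the first bound in~\eqref{eq:test} proves the first claim.

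For the second, let $\ell_\tau$ be the sum of $\|h_{\tau'}\|^2$ over the steps
$\tau'<\tau$ at which $v$ is kept, each term taken from the test of $v$ at that step. By
\eqref{eq:test}, $\one[v\in V_\tau]\,e^{\ell_\tau/D^2}$ is a supermartingale. The maximal
inequality gives $\Prb(\ell_r>tD^2)\le e^{-t}$. If $v$ is kept at step $\tau$, then
$K_{\tau+1}e_v=\Pi_{\tau+1}Nh_\tau$, and otherwise this column is zero. Hence
$X_{vv}\le1+D\ell_r$.

(d) Put $y_r=y$ and $y_j=\Pi_jNy_{j+1}$, so that $y_0=F_r^\top y$. For $0<j<r$, the vector
$y_{j+1}$ is supported on $V_{j+1}\subseteq V_{j-1}$. Therefore
\[
 \|y_j\|^2=y_j^\top Ny_{j+1}=y_{j-1}^\top y_{j+1}\le\|y_{j-1}\|\,\|y_{j+1}\|.
\]
We may assume $y^\top Ny\ne0$. The ratios $\|y_{j-1}\|/\|y_j\|$ can only increase as $j$
decreases, and the first is $\|y_{r-1}\|\ge|y^\top Ny|$. Thus
$\|y_0\|\ge|y^\top Ny|^r$.
\end{proof}

Let $\xi_0,\dots,\xi_r$ be independent uniform sign vectors, and set
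$g:=\sum_\tau K_\tau\xi_\tau$.

\begin{lemma}[Large trace gives a violation]\label{lem:local}
There are $b,\eta_1>0$ and a matrix $H$ whose rows cost $O_D(1)$ queries, with $b$,
$\eta_1$ and this cost independent of $r$ and $n$, such that the following holds. If
$\E\tr X>2n$, then one of the vectors $z=\clip(bHg)$ and $z=\clip(bHNg)$ satisfies
$\E\,z^\top(A-Y)z\ge\eta_1n$.
\end{lemma}

\begin{proof}
Write $\|y\|_*=(\E\|y\|^2)^{1/2}$. Since $\E gg^\top=\E X$, we have $\|g\|_*^2>2n$, and
Lemma~\ref{lem:process}(b) gives $\|N^2g\|_*^2\ge\frac12\|g\|_*^2$. Take $y=g$ if
$\|Ng\|_*\ge\frac12\|g\|_*$, and $y=Ng$ otherwise. In both cases,
\[
 \|Ny\|_*\ge\tfrac12\max\{\|y\|_*,\sqrt n\}.
\]
Since $\E g_v^4\le3\E X_{vv}^2$, Lemma~\ref{lem:process}(c) gives
$\E\|y\|_4^4\le\poly(D)\,n$.

Split the rows and columns of $N-\Psi(T)$ according to $B_0$. By Lemma~\ref{lem:filter} and
H\"older's inequality,
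\[
 \|(N-\Psi(T))y\|\le\tfrac1{10}\|y\|+4\sqrt D\,|B_0|^{1/4}\|y\|_4 .
\]
For large $D$, the last term has root mean square at most $\sqrt n/10$. Also
$0\le\Psi(t)\le\frac1{10}+C_D(1-t)_+$, where $C_D$ is the Lipschitz constant of $\Psi$.
Combining these bounds gives $C_D\|(1-T)_+y\|_*\ge\sqrt n/5$. Now apply
Lemma~\ref{lem:clip} with $\theta=1$.
\end{proof}

\subsection{Find the remaining violations by sampling}\label{sec:sample}

Set
\[
 r=\Bigl\lfloor\frac{\gamma\log n}{4\log D}\Bigr\rfloor,\qquad
 k=\bigl\lceil nD^{-(1+c)r}\bigr\rceil .
\]
Draw $k$ independent uniform vertices, and let $\mathcal U$ be the span of the
corresponding columns of $K_r$. Let $\mathcal Z$ consist of the vectors $\clip(\Theta u)$,
$u\in\mathcal U$, with each coordinate rounded toward zero to a multiple of $1/D$.

\begin{lemma}[Small trace gives a violation]\label{lem:global}
Suppose $\E\tr X\le2n$ and $\sdp(A)>f(\bar Y)+2\eps$. For large $n$, with probability at
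least $1/2$, some $z\in\mathcal Z$ satisfies $z^\top(A-Y)z\ge\eta_0n/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:process}(c) and Markov's inequality, with probability at least $3/4$ we
have $\|K_r\|_F^2\le16n$ and $|V\setminus V_r|\le32n/D$. Condition on such an outcome.
Write $a_v=K_re_v$ and
\[
 B=B_0\cup(V\setminus V_r)\cup\{v:\|a_v\|^2>D\},\qquad\text{so that}\quad|B|=O(n/D).
\]
Put $\Sigma=\sum_{v\notin B}a_va_v^\top$ and $\lambda=20D(n/k)\log n$. Apply
Lemma~\ref{lem:bernstein} to the matrices
\[
 \tfrac nk\,\one[v\notin B]\,(\Sigma+\lambda)^{-1/2}a_va_v^\top(\Sigma+\lambda)^{-1/2}
\]
of the sampled vertices $v$, which have norm at most $1/(20\log n)$. With probability at
least $1-2/n$, every unit vector $y\perp\mathcal U$ satisfies
$y^\top\Sigma y\le\frac12(y^\top\Sigma y+\lambda)$, that is, $y^\top\Sigma y\le\lambda$.

Suppose such a $y$ also vanishes on $B$. Then Lemma~\ref{lem:process}(d) gives
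\[
 (y^\top Ny)^{2r}\le y^\top K_ry\le(y^\top\Sigma y)^{1/2}\le\sqrt\lambda .
\]
For large $n$, it follows that $y^\top Ny\le2D^{(1+c)/4}$, and so
$y^\top\Psi(T)y\le3D^{(1+c)/4}$. Recall that $\Psi\ge0$, with $\Psi\ge D^{1/4+c}$ on
$[0,\zeta_0]$. Hence the projection of $y$ onto the eigenvectors of $T$ with eigenvalues at
most $\zeta_0$ has squared norm at most $3D^{-3c/4}$.

This holds for every unit vector orthogonal to $\mathcal U+\R^B$. Therefore the vector $u$
of Corollary~\ref{cor:witness} is within $O(D^{-3c/8}\sqrt n)$ of $\mathcal U+\R^B$. The map
$\clip$ is $1$-Lipschitz and bounded, so some $z\in\mathcal Z$ satisfies
\[
 \|z-\clip(\Theta u)\|=O\bigl(D^{-3c/8}\sqrt n+\sqrt{|B|}+\sqrt n/D\bigr).
\]
Since $\eta_0$ does not depend on $D$, the claim follows for large $D$.
\end{proof}

\subsection*{Putting it together}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
Fix $D$ large enough for the preceding lemmas and for $D^{c/2}\ge8$. This choice depends
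only on $d$ and $\eps$. One \emph{trial} fixes fresh randomness for all the objects above
and forms three candidates. Two of them are the vectors in Lemma~\ref{lem:local}.

The third is chosen from $\mathcal Z$. A member of $\mathcal Z$ is determined by the
position of its $k$ coefficients relative to $O(n)$ hyperplanes, so
$|\mathcal Z|\le n^{O(k)}$. Sample $O(k\log n)$ fresh vertices $v$, and choose
$z\in\mathcal Z$ to maximize the sample average of $z_v((A-Y)z)_v$. By Hoeffding's
inequality and a union bound, with high probability this $z$ is within $\eta_0n/4$ of the
best value of $z^\top(A-Y)z$ over $\mathcal Z$.

The entries of $K_r$ are inner products of rows of $F_r$. So this maximization needs only
the rows of $F_r$ at the sampled vertices and at their neighbors in $A$. By
Lemma~\ref{lem:process}(a), the number of queries is
\[
 O\bigl(k(8D)^r\log n\bigr)=O\bigl(nD^{-cr/2}\log n\bigr)
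 =O\bigl(n^{1-c\gamma/8}\log n\bigr).
\]
Afterwards, a coordinate of this candidate requires one more row of $F_r$. A coordinate of
$g$ requires the rows of $F_0,\dots,F_r$ at $O(D^{2r})$ vertices. Thus all three candidates
have oracles of cost $O(D^{4r})=O(n^\gamma)$.

Let $\eta=\min\{\eta_0/8,\eta_1/4\}$, and suppose $\sdp(A)>f(\bar Y)+2\eps$. Every candidate
has $z^\top(A-Y)z\le2n$. So Lemmas~\ref{lem:filter}, \ref{lem:local} and~\ref{lem:global}
show that, with probability bounded away from zero, some candidate has
$z^\top(A-Y)z\ge2\eta n$.

Run $O(\log n)$ trials, and estimate the quadratic form of each candidate within
$\eta n/2$ using $O(\log n)$ fresh vertices. Return a candidate whose estimate is at least
$3\eta n/2$. If there is none, report the upper bound. This proves the lemma with
$c_1=c/9$.
\end{proof}

\section{Solution Recovery for Max-Cut}\label{sec:recovery}

We first reduce an arbitrary graph to a sparse matrix, and then round the solution.

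\subsection{Reduce the degree}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
Assume $1/\eps$ is an integer. Let $V$ be the set of the $n=2m$ half-edges. Let $R$ be the
permutation matrix that exchanges the two halves of each edge, and let $J$ average over the
half-edges of each vertex. Place a power of a constant-degree expander on the half-edges of
each vertex. This gives a symmetric stochastic matrix $W$ with $O_\eps(1)$ entries per row
and $\|W-J\|\le\eps$. Set
\[
 A=-(1-\eps)WRW .
\]
A row of $A$ costs $O_\eps(1)$ queries to $G$, and $\|A+JRJ\|\le3\eps$.

Given a solution $x$ for $A$, let $\bar x_v$ be its average over the half-edges of $v$. The
value of $x$ is within $3\eps$ of
$-\frac1m\sum_{uv\in E(G)}\langle\bar x_u,\bar x_v\rangle$. Since $G$ has no self-loops,
extending the $\bar x_v$ to unit vectors with private coordinates leaves this sum unchanged.
Conversely, vectors on the vertices can be copied to their half-edges. Hence
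$|\sdp(A)-(2\SDP-1)|\le3\eps$.

Apply Theorem~\ref{thm:main} for each $s\in\{\eps,2\eps,\dots,1\}$. Keep the largest $s$
for which a solution is returned, or $s=0$ and the zero solution if there is none. With
high probability $s<1$, and the run at $s+\eps$ shows that $\sdp(A)\le f(s)+4\eps$. Thus
\begin{equation}\label{eq:sandwich}
 s-3\eps\le2\SDP-1\le f(s)+7\eps .
\end{equation}
Output $\sigma=\frac12(1+(s-3\eps)_+)$ and rescale $\eps$.
\end{proof}

\subsection{Round the solution}

Give each vertex $v$ the vector $x_v$ of a uniformly random one of its half-edges, and put
$t_{uv}=-\langle x_u,x_v\rangle$. The expected average of $t_{uv}$ over the edges is at
least $s-3\eps$. For $\rho\in[0,1]$, place $v$ according to the sign of
\[
 \sqrt\rho\,\langle x_v,\Gamma\rangle+\sqrt{1-\rho\|x_v\|^2}\;\Gamma_v,
\]
where $\Gamma$ is a standard Gaussian vector and the $\Gamma_v$ are independent standard
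Gaussians. This uses one oracle call per vertex. The edge $uv$ is cut with probability
$\frac12+\frac1\pi\arcsin(\rho t_{uv})$~\cite{gw,zwick}.

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Take $\rho=0.94$. We claim that
\[
 1+\tfrac2\pi\arcsin(0.94t)\ge0.945+0.724t\qquad(-1\le t\le1).
\]
On $[-1,0]$ the left side is concave, with endpoint values $0.2216\ldots$ and $1$. On
$[0,1]$ it is convex, and its tangent at $t=0.6$ has intercept above $0.946$ and slope above
$0.7246$. This proves the claim.

The expected fraction of edges cut is therefore at least
$\frac12(0.945+0.724(s-3\eps))$. We output this number, which is at most $\OPT$. For
$s\in[0,1]$,
\[
 (0.945+0.724s)(1+\lambda_0s)-0.801(1+\lambda_0)(1+s)\ge0.0065-0.053s+0.124s^2>0,
\]
since the last quadratic has negative discriminant. Equivalently,
$0.945+0.724s>0.801(1+f(s))$. By~\eqref{eq:sandwich}, the output is at least
$0.801\SDP-O(\eps)$. For small $\eps$ this exceeds $0.8005\OPT$, and the slack absorbs the
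$o(1)$ failure probability in the statement about the expected cut.
\end{proof}

\begin{corollary}[Gap problems]\label{cor:gaps}
Each of the following tasks can be done with $O(m^{1-\delta})$ queries for some $\delta>0$.
\begin{enumerate}
\item[(a)] Approximating $\SDP$ within any fixed ratio below $(2+\sqrt2)/4=0.8535\ldots$.
\item[(b)] Distinguishing $\OPT\ge1-\xi$ from $\OPT\le1-1.2\sqrt\xi$, for any fixed
$\xi\in(0,1)$.
\item[(c)] Distinguishing $\OPT\ge p$ from $\OPT\le\frac12+\xi$, for any fixed
$p>2-\sqrt2=0.5857\ldots$ and some $\xi=\xi(p)>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use~\eqref{eq:sandwich} with small $\eps$. Part (a) follows from
$1+f(s)\le(1+\lambda_0)(1+s)$.

For (b), we have $1-s\le\sqrt2(1-f(s))$. So $\OPT\ge1-\xi$ forces $\sigma\ge1-1.42\xi$. Such
an output implies $\OPT\ge1-\sqrt{1.42\xi}$, because $\OPT\ge1-\sqrt{1-\SDP}$~\cite{gw}.

For (c), we have $2p-1>f(0)$, so $\OPT\ge p$ forces $s-3\eps\ge s_0$ for some $s_0(p)>0$.
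Given such an output, round with $\rho=\sqrt{s_0/2}$. Since
$\arcsin(\rho t)\ge\rho t-\rho^3$, this gives $\OPT\ge\frac12+\rho^3/\pi$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

The hard instances are random unions of copies of $K_4$. Notation in this section is
independent of Section~\ref{sec:main}, and implicit constants are absolute.

\begin{theorem}[Linear lower bound]\label{thm:lower}
On graphs with $n$ vertices, $\Omega(n)$ edges and maximum degree $81$, distinguishing
$\OPT\ge2/3$ from $\SDP\le0.5968$ requires $\Omega(n)$ queries.
\end{theorem}

The odds of $2/3$ exceed $1.351$ times the odds of $0.5968$, so this implies
Theorem~\ref{thm:lowerintro}.

Let $4$ divide $n$. Give each vertex $27$ \emph{stubs}, and match the stubs bijectively to
the slots of $27n/4$ \emph{blocks} with four slots each. Put a copy of $K_4$ on each block
and discard self-loops. In $\mathcal D_0$, the bijection is uniform. In $\mathcal D_1$, first
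choose a uniform $x\in\{\pm1\}^n$ with sum zero. Then choose the bijection uniformly among
those that give every block two stubs of each sign. A \emph{block query} names a stub and
reveals its entire block.

\begin{lemma}[Indistinguishability]\label{lem:tv}
The transcripts of $Q$ adaptive block queries under $\mathcal D_0$ and $\mathcal D_1$ have
total variation distance $O(\sqrt{Q/n})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Under $\mathcal D_1$, the cut $x$ contains four edges of every block, so $\OPT\ge2/3$. Under
$\mathcal D_0$, the incidence graph between vertices and blocks is simple with probability
bounded away from zero, as in any configuration model with fixed degrees. Conditioned on
this event it is uniform. By Lemma~\ref{lem:bdh}, the least adjacency eigenvalue of $G$ is
then at least $(\sqrt{26}-\sqrt3)^2-27-o(1)>-15.67$ with high probability. This gives
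$\SDP\le\frac12(1+15.67/81)<0.5968$.

Each graph query can be simulated by an expected constant number of block queries.
Amplifying a distinguishing algorithm and truncating long runs therefore separates
$\mathcal D_0$ from $\mathcal D_1$ with constant advantage, at a constant-factor cost. Now
apply Lemma~\ref{lem:tv}.
\end{proof}

To prove Lemma~\ref{lem:tv}, assume that $Q/n$ is below a small constant, and that the
algorithm is deterministic and never queries a revealed stub. Expectations over transcripts
refer to $\mathcal D_0$. Counting bijections shows that the likelihood ratio after $s$
queries is $c_sL_s$, where
\[
 L_s=\E_x\prod_{\text{revealed blocks}}\tfrac83\,\one[x\text{ sums to zero on the block}],
 \qquad
 c_s=\prod_{0\le i<2s}\Bigl(1-\frac1{27n-2i}\Bigr).
\]
Note that $1-O(Q/n)\le c_s\le1$.

\subsection*{Step 1. Unfold the transcript into a forest}

The nodes of the forest are occurrences of vertices, ordered by creation. The first node of
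a vertex is its \emph{representative}, and $S$ is the current set of representatives.
Suppose the queried stub belongs to $v$. If $v$ has no node, we create a root for it and
perform a \emph{link step} at that root. A \emph{block step} then reveals the slot of the
stub and gives the representative of $v$ three children, one for each other slot. For each
child $u$ in turn, a link step reveals its stub. If the vertex of this stub already has a
representative $w$, then $u$ \emph{collides} with $w$.

Give the roots independent uniform signs $\sigma_u$. Given the sign of a parent, give the
three children of each of its blocks uniformly random signs that make the block sum to zero.
The product of the signs over $0$, $2$ or $4$ nodes of a block has mean $\nu_0=1$,
$\nu_2=-1/3$ or $\nu_4=1$, respectively. The link step at $u$ contributes the factor
\[
 \phi_u=1+\sigma_u\sigma_w\ \text{ if $u$ collides with $w$},\qquad
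 \phi_u=1-\sigma_u\frac{\sum_{w\in S}\sigma_w}{n-|S|}\ \text{ otherwise},
\]
where $S$ is taken before the step. Factors of the first kind identify the signs of two
nodes. Those of the second kind turn independent uniform signs into signs drawn without
replacement from a balanced vector. Hence $L_s=\E_\sigma\prod_u\phi_u$ after each complete
query.

We may write $\phi_u=1+\sigma_u\sum_{w<u}z_w\sigma_w$ so that, given the past, the following
hold.
\begin{enumerate}
\item[(i)] A collision with a given $w$ has probability at most $2/n$, and then $z=e_w$.
If there is no collision, then $|z_w|\le2/n$ for all $w$.
\item[(ii)] If $u$ is not a root, then $\mu:=\E z$ has at most three nonzero entries, each
at most $1/n$ in absolute value.
\end{enumerate}
For a root, (i) is immediate. Otherwise, let $p_w$ count the unrevealed stubs of $w\in S$,
and let $I$ consist of the parent and the earlier siblings of $u$. Completed blocks sum to
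zero. So wherever the earlier factors are nonzero,
\[
 27\sum_{w\in S}\sigma_w=\sum_{w\in S}p_w\sigma_w+\sum_{w\in I}\sigma_w .
\]
When there is no collision, we can therefore take $z=-(p+\one_I)/(27(n-|S|))$ without
changing the product. If $M\ge n$ stubs are unrevealed, a collision with $w$ has probability
$p_w/M$, and no collision has probability $27(n-|S|)/M$. Thus $\mu=-\one_I/M$.

For a set $U$ of nodes of even size, let
$L(U)=\E_\sigma\bigl[\prod_{w\in U}\sigma_w\prod_u\phi_u\bigr]$, using the factors created so
far. We compare it with a nonnegative quantity $K(U)$. Initially
$L(\emptyset)=K(\emptyset)=1$. When a root is created, both are zero on the sets that contain
it. Below, primes denote values after a step.

At a block step, let $W$ be the unique even subset of the new block that agrees with $U$ on
the children. Then
\begin{equation}\label{eq:block}
 L'(U)=\nu_{|W|}\,L(U\triangle W),\qquad K'(U):=\omega^{|W|/2}K(U\triangle W),
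 \qquad\omega:=0.112 .
\end{equation}
At a link step at $u$, write $U_w=U\triangle\{u,w\}$. Then
\begin{equation}\label{eq:link}
 L'(U)=L(U)+\sum_{w<u}z_wL(U_w),\qquad K'(U):=K(U)+\sum_{w<u}E_{uw}K(U_w),
\end{equation}
where $E_{uw}=E_{wu}:=9/n+\lambda\one[u\text{ collides with }w]$, for a small constant
$\lambda\in(0,1)$. By induction, $K(U)=0$ implies $L(U)=0$. The value of $\omega$ is chosen so
that $78\omega^2<1$ and $\omega>\nu_2^2$.

\subsection*{Step 2. Bound the comparison process}

\begin{lemma}\label{lem:K}
After the last query, $\E\log K(\emptyset)=O(Q/n)$.
\end{lemma}

\begin{proof}
Let $P$ have entry $\omega$ from each node to each of its children. Let $P_0$ have entry
$\omega$ between distinct children in the same block. Roots have at most $81$ children, and
other nodes at most $78$. The rows of $P^j$ have disjoint supports, so
$\|P^j\|^2\le\frac{81}{78}(78\omega^2)^j$. Hence
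\[
 \Phi:=\Bigl(\sum_{j\ge0}P^j\Bigr)^{\!\top}(I+P_0)\Bigl(\sum_{j\ge0}P^j\Bigr)
\]
has norm at most an absolute constant $\varphi$. Take $\lambda=1/(108\varphi)$. There are at
most $4Q$ nodes, so $\|E\|\le27\lambda+36Q/n\le1/(2\varphi)$. Consequently
$\Xi:=\sum_{j\ge0}\Phi(E\Phi)^j$ has norm at most $2\varphi$. Its entries only increase over
time.

Unroll the recursions. Then $K(U)$ is the total weight of all ways to select an even subset
of each block, and at most one pair at each link step, with symmetric difference $U$. Split
each selected four-element subset into two pairs of weight $\omega$ by a fixed rule. If
$U=\{u,w\}$, the selected pairs contain a simple path from $u$ to $w$, and removing it leaves
a selection counted by $K(\emptyset)$.

Consecutive pairs on this path never come from the same block. So between link pairs, the
path climbs the forest, possibly moves to a sibling, and descends. The total weight of all
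such paths is at most $\Xi_{uw}$, and therefore $K(\{u,w\})\le\Xi_{uw}K(\emptyset)$.

Thus a link step at $u$ increases $\log K(\emptyset)$ by at most
$\sum_{w<u}E_{uw}\Xi_{uw}$, where $\Xi$ is evaluated before the step. The conditional mean of
$E_{uw}$ is at most $11/n$. The expected total increase is at most
$\frac{11}n\E\,\one^\top\Xi\one$ for the final matrix $\Xi$, which is $O(Q/n)$.
\end{proof}

\subsection*{Step 3. Control the adaptive choices}

For an integer $r\ge1$, define $\Gamma(a,K)=a^{2r+2}/K^r$, with $\Gamma(0,0)=0$. Put
$G(U)=\Gamma(L(U),K(U))$ and $H=29$. Since $\omega>\nu_2^2$, we can fix $r$ so large that
$\Gamma(\nu_2,\omega)\le1/(3H^2)$.

\begin{lemma}\label{lem:G}
At any stopping time, $\E\,G(\emptyset)\le1+O(Q/n)$.
\end{lemma}

\begin{proof}
We first show that at a link step, conditionally on the past,
\begin{equation}\label{eq:Glink}
 \E\,G'(U)\le\Bigl(1+\frac Cn\Bigr)G(U)+\frac Cn\sum_{w<u}G(U_w)
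\end{equation}
for a constant $C$. Set $\mu=0$ if $u$ is a root. Let
\[
 \rho_w=\frac3n+\one[u\text{ collides with }w],\qquad
 b=\sum_w(z_w-\mu_w)L(U_w),\qquad J=\lambda\sum_w\rho_wK(U_w).
\]
Then $L(U)\,\E b=0$. For a root, this holds because $L$ vanishes on the sets containing $u$.
We also have $|z_w-\mu_w|\le\rho_w$, $\sum_w\rho_w\le2$ and $\E\rho_w\le5/n$. So
Lemma~\ref{lem:convex}(a) gives $\E\,\Gamma(b,J)\le O(1/n)\sum_wG(U_w)$, and
Lemma~\ref{lem:convex}(b) gives
\[
 \E\,\Gamma\bigl(L(U)+b,\ K(U)+J+\E J\bigr)\le G(U)+O(1/n)\sum_wG(U_w).
\]
Finally, $L'(U)=L(U)+b+\sum_w\mu_wL(U_w)$ and
$K'(U)\ge K(U)+J+\E J+\sum_w|\mu_w|K(U_w)$. Another application of
Lemma~\ref{lem:convex}(a) proves~\eqref{eq:Glink}.

Give each new node a \emph{credit} $h_u=H$. Call the parent in a block step, or the node $u$
in a link step, \emph{active}, and reduce its credit by one. A node is active at most $28$
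times, so credits remain in $[1,H]$. Consider the potential
\[
 \sum_U\pi(U)G(U),\qquad
 \pi(U)=j!\,(\alpha/n)^j\prod_{u\in U}h_u\quad\text{for }|U|=2j .
\]
Start with $\alpha=8CH$, and divide $\alpha$ by $1+C_1/n$ before each block or link step. The
constant $C_1$ is chosen below. There are at most $5Q$ steps, so $\alpha\ge4CH$ throughout if
$Q/n$ is small.

Expand the expected new potential using~\eqref{eq:block} and~\eqref{eq:Glink}. We claim that
the coefficient of an old $G(U)$ is at most $(1+O((j+1)/n))\,\pi(U)$, where $\pi$ uses the new
$\alpha$ and the old credits. Let $v$ be the active node. If $v\in U$, reducing its credit saves
at least $\pi(U)/H$.
\begin{itemize}
\item In a block step, a nonempty $W$ preserves $|U|$ only if $v\in U$ and $W$ is one of the
three pairs containing $v$. These terms total at most
$3H\,\Gamma(\nu_2,\omega)\pi(U)\le\pi(U)/H$. Every other nonempty $W$ enlarges $U$ and
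contributes $O((j+1)/n)\pi(U)$.
\item In a link step with $v\in U$, the terms with $w\in U$ total at most
$\frac Cn\cdot2j\cdot\frac n{j\alpha}\pi(U)\le\pi(U)/(2H)$. The terms with $w\notin U$ total
at most $\frac Cn\cdot4Q\cdot H\pi(U)\le\pi(U)/(2H)$.
\item In a link step with $v\notin U$, the terms with $w\in U$ total at most
$(2CHj/n)\pi(U)$. The terms with $w\notin U$ total $O((j+1)/n)\pi(U)$.
\end{itemize}
This proves the claim. Choose $C_1$ so that its factor is at most
$1+C_1(j+1)/n\le(1+C_1/n)^{j+1}$. The reduction of $\alpha$ cancels $j$ of these powers. So the
potential, divided by $1+C_1/n$ at each step, is a supermartingale starting at $1$. The lemma
follows because the potential is at least $G(\emptyset)$.
\end{proof}

\subsection*{Putting it together}

\begin{proof}[Proof of Lemma~\ref{lem:tv}]
Let $\tau$ be the first $s$ with $L_s>2$, or $Q$ if there is none. Then $L_\tau\le16/3$, and
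$\E L_\tau\ge\E\,c_\tau L_\tau=1$. At time $\tau$ we have $K(\emptyset)\ge1$, and so
\[
 L_\tau^{2r+2}=G(\emptyset)+L_\tau^{2r+2}\bigl(1-K(\emptyset)^{-r}\bigr)
 \le G(\emptyset)+O(\log K(\emptyset)).
\]
As $K(\emptyset)$ never decreases, Lemmas~\ref{lem:K} and~\ref{lem:G} give
$\E L_\tau^{2r+2}\le1+O(Q/n)$. Hence $\E(L_\tau-1)^2=O(Q/n)$. In particular, $\tau=Q$ except
with probability $O(Q/n)$. The total variation distance is
$\E(1-c_QL_Q)_+=O(\sqrt{Q/n})$.
\end{proof}

\appendix
\section{Technical lemmas}

\subsection{A rational function}

The following construction is of the type used by Zolotarev and by Newman~\cite{newman}.

\begin{lemma}\label{lem:rational}
For $0<\zeta_0<1/\sqrt2$ and $t_{\max}>1$, there is a finite product
$P(t)=\prod_j\frac{t_j-t}{t_j+t}$, with all $t_j\ge1$, such that
$\max_{[1,t_{\max}]}|P|<P(\zeta_0)^2$. This function is positive and decreasing on $[0,1)$, and
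$|P|\le1$ on the closed right half-plane.
\end{lemma}

\begin{proof}
The last two properties hold for each factor. Let $u_j=(j-\frac12)h$ and $t_j=\cosh u_j$. The
infinite product over $j\ge1$ converges uniformly on $[0,t_{\max}]$, so it suffices to prove the
strict inequality for it. For $0\le\theta<\pi/2$, put
\[
 g_\theta(a)=-\log\Bigl|\tanh\frac{a+i\theta}2\Bigr|
 =\frac12\log\frac{\cosh a+\cos\theta}{\cosh a-\cos\theta}
 =2\sum_{\ell\text{ odd}}\frac{e^{-\ell|a|}\cos\ell\theta}{\ell}.
\]
This function is nonnegative, even and decreasing in $|a|$. Its integral over $\R$ is
$4\sum_{\ell\text{ odd}}\ell^{-2}\cos\ell\theta=\pi(\pi/2-\theta)$. We use the identity
\[
 \frac{\cosh u_j-\cosh u}{\cosh u_j+\cosh u}=\tanh\frac{u_j+u}2\,\tanh\frac{u_j-u}2 .
\]
For all real $u$, it gives
\[
 -h\log|P(\cosh u)|=h\sum_{j\in\mathbb Z}g_0(u_j+u)\ge2\int_h^\infty g_0,
\]
and the right side tends to $\pi^2/2$ as $h\to0$. For $\theta=\arccos\zeta_0>\pi/4$, it gives
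$-h\log P(\zeta_0)=h\sum_{j\in\mathbb Z}g_\theta(u_j)$, which tends to
$\pi(\pi/2-\theta)<\pi^2/4$. Take $h$ small.
\end{proof}

\subsection{Two convexity inequalities}

\begin{lemma}\label{lem:convex}
Let $\Gamma(a,K)=a^{2r+2}/K^r$ for $K>0$, and let $\Gamma(0,0)=0$.
\begin{enumerate}
\item[(a)] If $|c_i|\le\rho_i$, then
$\Gamma\bigl(\sum c_ia_i,\sum\rho_iK_i\bigr)\le\bigl(\sum\rho_i\bigr)^{r+1}\sum\rho_i\Gamma(a_i,K_i)$.
\item[(b)] If the random pair $(b,J)$ takes finitely many values and $a\,\E b=0$, then
\[
 \E\,\Gamma(a+b,\ K+J+\E J)\le\Gamma(a,K)+O_r(1)\,\E\,\Gamma(b,J).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By passing to a limit, we may assume that all second arguments are positive. The function
$(x,K)\mapsto x^{r+1}/K^r$ is convex and homogeneous of degree one for $x\ge0$, and hence
subadditive. Part (a) follows from this and $(\sum c_ia_i)^2\le\sum\rho_i\sum\rho_ia_i^2$.

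For (b), let $q=2r+2$. The binomial theorem gives
\[
 (a+b)^q\le a^{2r}\bigl(a^2+qab+2^qb^2\bigr)+2^qb^q,
\]
and both terms on the right are nonnegative. Use the denominator $(K+\E J)^r$ for the first and
$J^r$ for the second. The expectation in (b) is then at most
\[
 \frac{(a^2+2^q\E b^2)^{r+1}}{(K+\E J)^r}+2^q\,\E\,\Gamma(b,J).
\]
By subadditivity and Jensen's inequality, the first term is at most
$\Gamma(a,K)+2^{q(r+1)}\E\,\Gamma(b,J)$.
\end{proof}

\subsection{Cited results}

\begin{lemma}[Matrix Bernstein inequality~\cite{tropp}]\label{lem:bernstein}
Let $Z_1,\dots,Z_k$ be independent positive semidefinite $n\times n$ matrices with
$\|Z_i\|\le\rho$ and $\|\sum_i\E Z_i\|\le1$. Then
$\Prb\bigl(\|\sum_i(Z_i-\E Z_i)\|>1/2\bigr)\le2n\,e^{-1/(10\rho)}$.
\end{lemma}

\begin{lemma}[{Brito, Dumitriu, and Harris~\cite[Theorem~4]{bdh}}]\label{lem:bdh}
Let $Z$ be the biadjacency matrix of a uniformly random simple bipartite graph with $n$ left
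vertices of degree $27$ and $27n/4$ right vertices of degree $4$. With high probability, $Z$ has
rank $n$, and its least nonzero singular value is at least $\sqrt{26}-\sqrt3-o(1)$.
\end{lemma}

\begin{thebibliography}{99}\small
\bibitem{abs} S.~Arora, B.~Barak, D.~Steurer. Subexponential algorithms for Unique Games and related problems. FOCS 2010.
\bibitem{ak} S.~Arora, S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
\bibitem{bach} F.~Bach. Sharp analysis of low-rank kernel matrix approximations. COLT 2013.
\bibitem{bk} I.~Bender, R.~Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.
\bibitem{bl} Y.~Bilu, N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 2006.
\bibitem{bot} A.~Bogdanov, K.~Obata, L.~Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. FOCS 2002.
\bibitem{bdh} G.~Brito, I.~Dumitriu, K.~D.~Harris. Spectral gap in random bipartite biregular graphs and applications. \emph{Combin.\ Probab.\ Comput.}, 2022. arXiv:1804.07808.
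\bibitem{ckkmp} A.~Chiplunkar, M.~Kapralov, S.~Khanna, A.~Mousavifar, Y.~Peres. Testing graph clusterability: algorithms and lower bounds. FOCS 2018.
\bibitem{fr} Y.~Fei, R.~Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583, 2026.
\bibitem{fisher} M.~E.~Fisher. Critical temperatures of anisotropic Ising lattices. II. General upper bounds. \emph{Phys.\ Rev.}, 1967.
\bibitem{gw} M.~Goemans, D.~Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J.~ACM}, 1995.
\bibitem{gr} O.~Goldreich, D.~Ron. A sublinear bipartiteness tester for bounded degree graphs. \emph{Combinatorica}, 1999.
\bibitem{jk} A.~Jha, A.~Kumar. A sublinear time tester for Max-Cut on clusterable graphs. ICALP 2024.
\bibitem{kkmo} S.~Khot, G.~Kindler, E.~Mossel, R.~O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \emph{SIAM J.~Comput.}, 2007.
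\bibitem{newman} D.~J.~Newman. Rational approximation to $|x|$. \emph{Michigan Math.~J.}, 1964.
\bibitem{py} P.~Peng, Y.~Yoshida. Sublinear-time algorithms for Max Cut, Max E2Lin$(q)$, and Unique Label Cover on expanders. SODA 2023.
\bibitem{rvw} O.~Reingold, S.~Vadhan, A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders. \emph{Ann.\ of Math.}, 2002.
\bibitem{tang} E.~Tang. A quantum-inspired classical algorithm for recommendation systems. STOC 2019.
\bibitem{tropp} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found.\ Comput.\ Math.}, 2012.
\bibitem{y11} Y.~Yoshida. Optimal constant-time approximation algorithms and (unconditional) inapproximability results for every bounded-degree CSP. STOC 2011.
\bibitem{y26} Y.~Yoshida. Tolerant testing for bipartiteness and Unique Games. arXiv:2605.17760, 2026.
\bibitem{zk} L.~Zdeborov\'a, F.~Krzakala. Quiet planting in the locked constraint satisfaction problems. \emph{SIAM J.~Discrete Math.}, 2011.
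\bibitem{zink} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
\bibitem{zwick} U.~Zwick. Outward rotations: a tool for rounding solutions of semidefinite programming relaxations, with applications to MAX CUT and other problems. STOC 1999.
\end{thebibliography}

\end{document}
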